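# Every Semilinear Predicate in Logarithmic Time with Logarithmically Many States

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider $n$ anonymous agents which interact in random pairs and must evaluate a predicate of their inputs, with no probability of error. The predicates computable by finite-state agents are the semilinear ones, that is, Boolean combinations of thresholds and congruences. Majority is known to be computable in $O(\log n)$ expected time with $O(\log n)$ states. For parity, the best known protocol with polylogarithmically many states uses $O(\log^3 n)$ time and $O(\log^3 n)$ states.

We close this gap. Every semilinear predicate is computed by a leaderless, always correct, silent protocol with $O(\log n)$ states in $O(\log n)$ expected time. The time bound is optimal. The transition function is deterministic and depends on $n$ only through $\lceil\log_2 n\rceil$.

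The main step extracts $\Omega(\log n)$ binary digits of a count in $O(\log n)$ time, without agreement on any digit. The count is encoded as the angle of a complex number, which is stored as the mean of a population of constant-size samples. A local rule doubles this angle in constant time, and a single agent reads off the digits as they pass.

## 1 Introduction

A population can find the sign of a difference of two counts by amplifying it. Opposite opinions cancel, the survivors duplicate, and after logarithmically many doublings one opinion fills the population. Nothing has to be decided along the way, so the doublings can follow each other at constant intervals.

A remainder behaves differently. To learn the parity of a count by amplification, the population must repeatedly subtract a suitable even number, so that what is left stays small enough to be doubled. This is long division, and each digit of the quotient is a decision which concerns all agents. Spreading a decision takes logarithmic time. Schemes which settle one digit before computing the next therefore need time of order $\log^2 n$.

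This paper shows that the digits can be produced without this feedback. As a result, remainders can be computed within the same bounds as signs.

### 1.1 Problems and Model

We use the population protocol model [3]. In each *step*, an ordered pair of distinct agents, the initiator and the responder, is chosen uniformly at random. The two agents update their states by a deterministic transition function. A *round* is $n$ steps, and time is measured in rounds. The initial state of an agent depends only on its input symbol, and every state carries an output bit.

**Problem** PREDICATE$(\varphi)$

**Input:** A symbol from a fixed finite alphabet at each agent. We write $x$ for the vector of symbol counts.

**Question:** Decide whether $\varphi(x)$ holds.

A predicate is *semilinear* if it is a Boolean combination of *atoms* $F(x)\ge 0$ and $F(x)\equiv 0\pmod m$, where $F$ is affine with integer coefficients. These are exactly the predicates stably computable with a constant number of states [5].

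A configuration is *terminal* if no interaction changes any state. A protocol computes $\varphi$ *silently* if, with probability 1, it reaches a terminal configuration in which all agents output $\varphi(x)$. Its running time is the time to reach this configuration. A silent protocol is in particular stable, and its running time bounds its stabilization time.

As in [9], the protocol may depend on $L=\lceil\log_2 n\rceil$.

### 1.2 Our Results

We prove that every semilinear predicate is computed silently with $O(\log n)$ states in $O(\log n)$ expected time (Theorem 3).

| Predicates | States | Expected time | Reference |
|---|---|---|---|
| Majority | $O(\log n)$ | $O(\log n)$ | [9] |
| Parity and congruences | $O(\log^3 n)$ | $O(\log^3 n)$ | [11] |
| All semilinear predicates | $O(\log n)$ | $O(\log n)$ | Theorem 3 |

The time bound cannot be improved with any number of states.

**Observation 1.** *If $\varphi$ is not constant on inputs of size $n$, then every protocol for $\varphi$ needs $\Omega(\log n)$ expected time on some input of that size.*

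*Proof.* Some input gives $\Omega(n)$ agents the wrong initial output. If all symbols have the same initial output, take an input with the opposite answer. Otherwise, take an input in which all symbols are about equally frequent. Each of these agents must interact, which takes $\Omega(n\log n)$ expected steps by the coupon collector bound. ∎

We do not prove a matching lower bound on the number of states. For majority, an $\Omega(\log n)$ bound is known under assumptions called monotonicity and output dominance [2], which we do not claim for our protocol. The constants in our construction are very large, and we do not try to reduce them.

Sections 2 and 3 define the protocol and state the theorems. The proofs follow in Sections 4–7.

### 1.3 Comparison to the State-of-the-Art

**Other work on the problem.** Doty, Eftekhari, Gąsieniec, Severson, Stachowiak and Uznański [9] gave the time-optimal majority protocol and asked for a parity protocol optimal in both time and states. We settle the time, using no more states than their majority protocol.

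The first stable parity and congruence protocols with polylogarithmic time and states are due to Gąsieniec, Grodzicki, Jurdziński, Kowalski and Stachowiak [11]. They compare the input against powers of two, one comparison at a time. They leave open an adaptation of [9] which would lower the time to $O(\log^2 n)$. Their protocol needs only a constant-factor upper bound on $\log n$, whereas we use $L$ itself. The word-RAM simulation of [12] covers many more functions, but its time bound is also of order at least $\log^3 n$.

**Originality of methods.** The new ingredient is the routine READ of Section 3.1, which obtains a constant fraction of all digits in the time of a single broadcast. It adapts three known ideas:

- Recovering an angle from its repeated doublings is the principle of Kitaev's phase estimation [14].
- Turning samples with mean $z$ into a sample with mean $P(z)$ is a Bernoulli factory [13].
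- Holding information about a count in a population-wide signal on an attracting orbit is a technique of Dudek and Kosowski [10]. Their signal reflects the logarithm of the count in its period.

The exact arithmetic uses cancellation and doubling [4], at the constant speed first achieved in [9]. We give a separate analysis, because we need the amplified value and not only its sign. Comparing the input with a constructed multiple, and starting a slow protocol when an anomaly is detected, follow [4, 11]. The clock is that of [2], analyzed with exponential potentials as in [16, 17].

### 1.4 Other Related Work

Leaderless protocols with constantly many states need linear time to stabilize on parity and majority [6]. For majority, fast stabilization requires $\Omega(\log\log n)$ states [1]. If a small error probability is allowed, constantly many states suffice to compute every semilinear predicate in polylogarithmic time, with a leader [4] or without one [15]. Stable leader election takes $O(\log n)$ expected time with $O(\log\log n)$ states [7]. The dependence of the number of states on the size of the predicate is studied in [8]. Here the predicate is fixed.

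## 2 Preliminaries: Building Blocks

All constants may depend on $\varphi$. We assume that $n$ is large. For bounded $L$, the slow protocol of Section 3.4 is used alone. An event holds *with high probability* (w.h.p.) if it fails with probability $O(n^{-6})$. A flag which is copied at every meeting reaches all agents in $O(\log n)$ rounds w.h.p. [4]. We say that such a flag *spreads*.

### 2.1 Conditions and Claims

A *condition* is a pair $(F,m)$, where $F$ is an affine integer function and $m\ge1$. It *holds* if $F(x)\in\{0,m,2m,\dots\}$.

With the atom $F\ge0$ we associate the *group* of conditions $(F,1)$ and $(-F-1,1)$. In an atom $F\equiv0 \pmod m$ we may assume that all coefficients are nonnegative. Its group consists of $(F-j,m)$ for $0\le j<m$.

For every input, exactly one condition in each group holds. A *claim* is a choice of one condition from each group, and it determines a value of $\varphi$. The task is to find and verify the true claim. Let $k_0$ be the total number of conditions.

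### 2.2 Roles and Tosses

Each agent stores its input, $O(1)$ further bits, and one field with $O(L)$ values. The use of this field depends on the agent's *role*. There are four common roles: *clock*, *coin*, *watchdog* and *elector*. Each condition has five more roles of its own: *worker*, *scribe*, *sampler*, *real averager* and *imaginary averager*. The routines for different conditions run side by side.

When two agents meet and neither has interacted before, the initiator becomes a watchdog. Every other agent, after its first interaction, records whether it is the initiator in each of its next $\gamma$ interactions. This string selects its role, where $2^\gamma$ is at least the number of roles. Put $\eta=2^{-\gamma}/3$.

An agent obtains a *toss* by meeting a coin. The toss is heads if the agent is the initiator. Tosses are fair and independent.

### 2.3 The Clock, Phases and Hours

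Clocks hold counters, initially 0. When two clocks meet, the one with the smaller value increments it, and the initiator does so in case of a tie. Values are stored modulo the length of a *cycle* and compared cyclically.

A cycle consists of a constant number of *phases*, each spanning $\lambda L$ values. The first phase is idle. An agent enters the next phase when it meets a clock whose value lies in that phase. The rules of a phase apply only between two agents which are both in it.

We will see that the clock values stay close to an affine function $\tau(t)$ of the step number. One unit of $\tau$ is called a *tick*, and lasts $\Theta(n)$ steps. The constant $\lambda$ is chosen after the constants of all routines, so any task taking $O(\log n)$ rounds fits within a phase.

Let $c^*$ be the middle value of a phase. Some phases are divided into *hours* by boundaries $c^*=c_0<c_1<\cdots$, which are at least $H$ apart for a large constant $H$. A clock shows hour $h$ if its value lies in $(c_{h-1},c_h]$. Hour 0 comprises all earlier values, and the last hour comprises all later ones.

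### 2.4 Digits, Registers and Bundles

Fix a condition $(F,m)$. A scribe is either *free* or holds a *digit* $p\in[0,2L]$. We write

$$Z=\sum_{\text{digits }p}2^p,\qquad R=F(x)-mZ .$$

The protocol adds digits until the *residual* $R$ is zero.

Every agent has three integer *registers* $r,u,y\in[-M,M]$ for this condition. Here $M$ is a constant power of two, large enough to hold any coefficient of $F$, the constant term and $m2^{p_0}$ together. The constant $p_0$ is fixed in Lemma 4.

Powers of two are moved into registers by *expansion*. The owner of an exponent $p$ *releases* it by giving a *bundle* $p$ to an empty worker. When a bundle $p>p_0$ meets an empty worker, both workers receive a bundle $p-1$. On entering the next phase, a worker with a bundle $p\le p_0$ *deposits* it into a register and becomes empty. A deposit which would exceed the range of the register is not made.

## 3 Overview of Protocol Design

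The routines of Sections 3.1 and 3.2 use a unique *leader*, which Section 3.3 provides.

### 3.1 Main Routine: Reading Digits by Angle Doubling

The routine READ$(\ell)$ starts with the registers $y$ summing to $Y=2^\ell R$. It appends digits which approximate $R/m$ from below. Its parameters are

$$K=\lfloor L/N\rfloor,\quad b=\Big\lfloor\frac{\log_2L}{20k_0}\Big\rfloor,\quad B=2^b,\quad J=\lceil 3K/b\rceil,\quad G=\lceil C\log_2L\rceil,$$

where $C$, and then $N$, are large constants.

A *sample* is an element of $\{0,\pm1,\pm\mathrm i\}$. The dynamics is based on the polynomial

$$P(z)=\tfrac{19}{4}\,z^2\,(1-|z|^2)^3 .$$

It doubles the argument of $z$ exactly, and maps the annulus $0.3\le|z|\le0.7$ into itself. Lemma 5 provides constants $d,d'$ and a function $\mathrm{Sq}$ of $d$ samples and $d'$ tosses. If the samples are independent with mean $z$, then $\mathrm{Sq}$ returns a sample with mean $P(z)$.

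**Preparation.** The following takes a constant number of phases.

1. The registers $u$ are cleared and the workers emptied. The leader releases the exponent $L$, and depositing a bundle $p$ adds $2^p$ to $u$. Agents with $u>3$ then pass single units to agents with $u<3$.
2. Each sampler waits until it meets a clock past $c^*$. It then copies the pair $(u,y)$ of its next partner.
3. Each sampler uses this pair to draw a sample of *generation* 0. With probability $1-\kappa$, the sample is $1$ with probability $5u/16$ and is $0$ otherwise. With probability $\kappa$, the sample is $\mathrm i\operatorname{sgn}y$ with probability $|y|/M$ and is $0$ otherwise.

Here $\kappa$ is the largest multiple of $2^{-3K}$ in $[0,1)$ satisfying

$$\frac{16\kappa}{5(1-\kappa)M}\le\frac{2\pi\,2^{-K}}{m}.\tag{1}$$

A sampler realizes this probability by comparing $3K$ tosses with the binary expansion of $\kappa$, which needs $O(L)$ states.

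**Main phase.** The hours are $0,1,\dots,Jb+1$. Hours $b,2b,\dots,Jb$ are *long* and span $12G$ clock values. The other bounded hours span $H$ values. Within a long hour, the offsets $(0,4G]$ form the *loading segment* and the offsets $(9G,11G]$ form the *writing segment*.

A sampler stores an hour $h$, initially 0, and a buffer. It may also hold a *current* sample, of generation $h$, and an *old* sample, of generation $h-1$. An averager stores a multiple $a$ of $1/L$ in $[-1,1]$. The leader stores an integer $q\in[0,3B]$, initially 0. The rules are as follows.

> **(R1)** A sampler which meets a clock of hour $h'>h$ moves to hour $h'$ and empties its buffer. If $h'=h+1$, its current sample becomes its old sample. All its other samples are dropped.
>
> **(R2)** A sampler without a current sample is *collecting*. It copies into its buffer the current or old samples of generation $h-1$ held by the samplers it meets, until it has $d$ of them. It then records $d'$ tosses, and replaces the buffer by the current sample $\mathrm{Sq}(\text{buffer})$.
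>
> **(R3)** An averager is *loading* if the last clock it met was in a loading segment. A loading averager which meets a sampler with current sample $s$ sets $a:=\operatorname{Re}s$ or $a:=\operatorname{Im}s$, according to its role.
>
> **(R4)** Two averagers of the same role, neither of them loading, average their values. One rounds up and the other rounds down.
>
> **(R5)** The leader remembers the values of the last real and the last imaginary averager it met, rounded to multiples of $B^{-3}$. They form a complex number $\hat z$. Meeting a clock in a loading segment *arms* the leader. When the armed leader meets a clock in a writing segment, it disarms and computes
> $$\hat\phi\equiv\frac{\arg\hat z}{2\pi}-\frac qB\pmod 1,\qquad \hat\phi\in[-\tfrac12,\tfrac12).$$
> It then sets $q:=\lfloor B^2\hat\phi\rfloor-1$, truncated to $[0,3B]$.
>
> **(R6)** A free scribe remembers the hour $h$ of the last clock it met. For each position $k$ at which the new $q$ has a binary one, the leader tells $k$ to the next free scribe it meets. That scribe takes the digit $p=K+L-\ell-h-2b+k$, provided that $p\in[0,2L]$.

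The leader does not store the hour. It needs $O(B^8)$ states per condition, and hence $O(L)$ states in total.

**Theorem 1 (Reading).** *Suppose that there is one leader, that $0\le\ell\le L$, and that the registers $y$ sum to $2^\ell R\ge0$. With probability $1-o(1)$, the residual $R'$ after* READ$(\ell)$ *satisfies*

$$0\le R'\le 2m+O(2^{L-\ell-2K}).$$

### 3.2 Exact Scaling of the Residual

The routine SCALE$(\ell)$ computes $2^\ell R$ from the inputs and the digits. A worker may hold a *token*, which has a sign, a *level* $j\in[0,\ell]$ and a flag. The value of the token is $\pm2^{-j}$. New tokens are unflagged. There are four phases.

> **(S1)** On entry, each agent sets $r$ to the coefficient of its input symbol in $F$, and the leader adds the constant term. Workers become empty and digits become unreleased. The digits are then expanded. Scribes keep their digits after releasing them.
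>
> **(S2)** Depositing a bundle $p$ subtracts $m2^p$ from $r$. Two registers $r$ of opposite signs each move one unit towards zero.
>
> **(S3)** An agent with $r\ne0$ which meets an empty worker passes one unit of $r$ to it, as a token of level 0.
>
> **(S4)** The hours are $0,\dots,\ell$, with boundaries $H$ apart. Tokens of equal level and opposite signs cancel. A token of level $j$ is flagged when it meets a clock of hour greater than $j$. A flagged token which meets an empty worker splits into two tokens of level $j+1$.

If $\ell=0$, we stop after (S2) and set $y:=r$. Otherwise, at the end, $y$ is the sign of the agent's token if that token has level $\ell$, and is 0 in all other cases.

For $\ell>0$, a *leftover* is an unreleased digit, a bundle, a nonzero register $r$, or a token of level below $\ell$.

**Theorem 2 (Scaling).** *Suppose that there is one leader, that there are $O(\log n)$ digits, and that $R\ge0$. Suppose also that either $\ell=0$, or $\ell\le L+1$ and $2^\ell R\le n/L$. Then w.h.p.* SCALE$(\ell)$ *ends with $\sum y=2^\ell R$ and, if $\ell>0$, with no leftover.*

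### 3.3 Selecting a Leader

We need a selection which may fail to produce a leader, but almost never produces two. Each elector makes $L$ tosses, and becomes a *candidate* if all are heads. A constant number of *duels* follows, each taking two phases.

In the first phase of a duel, the other electors start blank. A candidate waits until it meets a clock past $c^*$. Then, for $p=1,\dots,\lceil\zeta L\rceil$, it tosses a bit $\beta$ and gives the *color* $(p,\beta)$ to the next blank elector it meets. Here $\zeta>0$ is a small constant. Colored electors copy their color to blank ones. A meeting of the colors $(p,0)$ and $(p,1)$ creates an objection.

In the second phase, objections spread, and candidates which receive one resign. A candidate which survives all duels is a leader.

**Proposition 1.** *W.h.p. there is at most one leader. With probability $\Omega(1)$ there is exactly one.*

### 3.4 Protocol for Semilinear Predicates

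**The cycle.** Each cycle starts by erasing the previous digits and leader. It then proceeds as follows, for all conditions in parallel.

1. *Selection.* Select a leader.
2. *Search.* For $\ell=0,K,\dots,(N-1)K$, run SCALE$(\ell)$ and then READ$(\ell)$. Afterwards the leader makes two tosses and writes a digit $0$ for each head.
3. *Test.* Run SCALE$(L+1)$. In the next phase, agents with a leftover spread an objection to the condition.
4. *Signing.* If every group contains a condition without objection, the leader chooses one from each group. It becomes a *signer* permanently and adopts this claim. The claim spreads to all agents which have none.
5. *Verification.* Agents with a claim run SCALE$(L+1)$ for its conditions.

The entry action of (S1) for the verification is performed once only, at the moment of adopting a claim. Only a signer adds the constant term. From then on, the agent ignores the erasure and items 1–4.

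A signer counts $C'L$ of its own interactions and then *halts*. The constant $C'$ is so large that w.h.p. the count outlasts a cycle. Halting spreads. A halted agent does nothing except pass on its claim, spread halting and take part in alarms. Agents output the value of $\varphi$ given by their claim, or 0 if they have none.

**Alarms.** An alarm is raised in three cases.

> **(A1)** Two signers meet.
>
> **(A2)** An agent halts while holding a leftover for a condition of its claim.
>
> **(A3)** A watchdog without a claim is the initiator in $4L$ of its interactions in a row.

Alarms spread. Alarms, claims and halting are passed on in this order, before any other rule and regardless of phases. An alarmed agent forgets everything except its input and the alarm. It runs the following slow protocol with the other alarmed agents, and takes its output from it.

**The slow protocol.** This is the protocol of [3], run for each atom. Every agent starts as a *collector*, holding the coefficient of its input symbol. For a threshold, values lie in a fixed interval $[-s,s]$, where $s$ exceeds all coefficients in absolute value. For a congruence, values are residues.

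A collector which meets another agent takes as much of that agent's value as fits, and the other agent ceases to be a collector. If both are collectors, the initiator takes. Both agents then record the truth of the atom at the collector's value.

Only $O(n)$ interactions change a value or a collector bit. Indeed, there are $n-1$ demotions, and every other change reduces the total absolute value held by non-collectors. When no change is possible, the unique collector holds the whole sum, or is saturated with the sign of all remaining values. Its verdict is then correct. Hence, from any reachable configuration with an alarm, a correct terminal configuration is reached in $O(n^3)$ expected steps.

**Theorem 3 (Semilinear predicates).** *For every semilinear predicate $\varphi$, this protocol has $O(\log n)$ states and computes $\varphi$ silently. On every input, its running time is $O(\log n)$ in expectation, and $O(\log^2n)$ with probability $1-O(n^{-2})$.*

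## 4 Analysis of the Building Blocks

### 4.1 Drift Estimates

We write $\Delta X_t=X_{t+1}-X_t$, and $\mathbb E_t$ for expectation conditioned on the first $t$ steps. Vector norms are $\ell_1$ norms, and matrix norms are the induced ones. An estimate which relies on an earlier event is applied up to the first step at which that event fails, and the failure probabilities are added.

**Lemma 1.** *Consider adapted processes over at most $n^{1.1}$ steps. Each of the following holds w.h.p.*

*(a) If $|\Delta X_t|=O(n^{0.1})$, then $X_t-X_0$ is always within $n^{0.7}$ of $\sum_{s<t}\mathbb E_s\Delta X_s$. If moreover $X_0\ge 0$ and $\mathbb E_t\Delta X_t\le(\beta-aX_t)/n$, with $0<a\le1$ and $\beta\ge0$, then*
$$X_t\le e^{-at/n}X_0+\beta/a+n^{0.7}.$$

*(b) Let $X$ take values in $\{0\}\cup[1,\infty)$, with $X_0\le n^{O(1)}$ and $\mathbb E_t\Delta X_t\le-\Omega(X_t/n)$. Then $X$ reaches 0 within $O(\log n)$ rounds.*

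*(c) Let $D_t$ have $O(\log n)$ coordinates and bounded increments. Suppose that $\mathbb E_tD_{t+1}=T_tD_t+e_t$ and $\|T_t-I\|=O(1/n)$. Then there is a process $D'$ with $D'_0=D_0$, with $\|D'_t-D_t\|\le n^{0.71}$, and with*
$$\|D'_{t+1}\|\le\|T_t\|\,\|D'_t\|+\|e_t\|+O(n^{-0.29}).$$

*In (a) and (c), the failure probability is $e^{-n^{\Omega(1)}}$.*

*Proof.* The first part of (a) is Azuma's inequality with a union bound over $t$. For the second part, unroll the recursion. Apply Azuma's inequality to the martingale differences weighted by $(1-a/n)^{t-1-s}$.

Part (b) follows from Markov's inequality.

For (c), let $E_t=\sum_{s<t}(D_{s+1}-\mathbb E_sD_{s+1})$. By (a), applied to each coordinate, $\|E_t\|\le n^{0.71}$. The process $D'=D-E$ satisfies $D'_{t+1}=T_tD'_t+e_t+(T_t-I)E_t$. ∎

### 4.2 Roles and the Clock

W.h.p. all agents have roles after $O(\log n)$ rounds. At least $n/2$ agents select their role by a recorded string. For a fixed string, sum over the agents which have started recording their conditional probability of obtaining it, minus $2^{-\gamma}$. This is a martingale with bounded increments. By Lemma 1(a), w.h.p. every role has at least $\eta n$ agents. We assume this from now on.

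**Lemma 2.** *There are constants $A,\alpha>0$, independent of $\lambda$, for which the following holds w.h.p. From some step $O(n\log n)$ until step $n^{1.1}$, and as long as no agent is halted or alarmed, for every $k\ge0$ at most $Ae^{-\alpha k}n$ clocks differ from $\tau(t)$ by more than $k$.*

*Proof.* We first treat the counters as unbounded. Start at a fixed step $O(n\log n)$ by which all roles are assigned. W.h.p. all values are then $O(\log n)$.

Let $v_1\ge\dots\ge v_\nu$ be the values. In a meeting of two clocks, $v_i$ is incremented with probability $p_i=2(i-1)/(\nu(\nu-1))$. The way ties are broken does not affect the multiset of values.

For $\alpha\le2^{-8}$, let $\Psi=\sum_{i,j}e^{\alpha(v_i-v_j)}$. Since $e^{\pm\alpha}\le1\pm\alpha+\alpha^2$, the expected change of $\Psi$ in such a meeting is at most

$$\frac{4\alpha^2}{\nu}\Psi-\alpha\sum_{i<j}(p_j-p_i)\big(e^{\alpha(v_i-v_j)}-e^{-\alpha(v_i-v_j)}\big).$$

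All terms of the sum are nonnegative. Keep those with $i$ among the first $\lceil\nu/4\rceil$ indices and $j$ among the last $\lceil\nu/4\rceil$. For these pairs $p_j-p_i\ge1/(2\nu)$. Their terms $e^{\alpha(v_i-v_j)}$ add up to at least $\Psi/16$, because $\Psi$ is a product of two sums and we keep the largest quarter of each. The expected change is therefore at most

$$\frac{4\alpha^2}{\nu}\Psi-\frac{\alpha}{2\nu}\Big(\frac{\Psi}{16}-\nu^2\Big)\le-\frac{\alpha}{64\nu}\Psi+\frac{\alpha\nu}{2}.\tag{2}$$

Two clocks meet with constant probability in each step. First take $\alpha=2^{-8}$. By (2), $\mathbb E\Psi=O(n^2)$ after $O(\log n)$ further rounds and at all later times. So w.h.p. $\Psi\le n^{10}$ from then until step $n^{1.1}$.

Now take $\alpha=2^{-8}/100$. Every term of the new $\Psi$ is at most $n^{0.1}$, so $\Psi/\nu$ has increments $O(n^{0.1})$. By (2) and Lemma 1(a), $\Psi/\nu=O(n)$ after another $O(\log n)$ rounds, and this bound persists.

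Let $\bar v$ be the mean value. Then $\Psi$ is the product of the two sums $\sum_i e^{\pm\alpha(v_i-\bar v)}$. Each is at least $\nu$ by Jensen's inequality, so each is $O(n)$. This gives the tail bound around $\bar v$. By Lemma 1(a), $\bar v$ stays within $o(1)$ of an affine function of slope $(\nu-1)/(n(n-1))$, which we take as $\tau$.

All values are within $O(\log n)$ of each other throughout. For large $\lambda$, cyclic comparison therefore agrees with ordinary comparison. ∎

Every agent meets a clock in every $O(\log n)$ rounds, w.h.p. It follows that all agents pass through the phases in order. They are all in the same phase for all but $O(L)$ of its $\lambda L$ ticks, where the implied constant does not depend on $\lambda$.

In a phase with hours, let $I_h$ be the interval of steps in which $\tau\in[c_{h-1}+H/4,\;c_{h-1}+H/2]$. Let $t_h$ be its last step, and let $t_0$ be the step at which $\tau=c_0-H/2$. An interaction is *$h$-early* if it involves a clock of hour greater than $h$. We fix

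$$\rho=\eta/20,\qquad\varepsilon=\rho/100 .$$

**Lemma 3.** *If $H$ is large enough, then w.h.p. the following hold for all $h$.*

*(a) Throughout $I_h$, at least half of the clocks show hour $h$.*

*(b) At most $O(e^{-\alpha k}n)+n^{0.7}$ interactions of the phase are $h$-early before $\tau=c_h-k$. In particular, at most $\varepsilon n$ are $h$-early up to step $t_h$.*

*Proof.* During $I_h$, the value $\tau$ is at least $H/4$ from both ends of hour $h$. Lemma 2 gives (a). A step with $\tau=c_h-k'$ is $h$-early with probability at most $2Ae^{-\alpha k'}$. Summing over steps and applying Lemma 1(a) gives (b). ∎

### 4.3 Expansion

Let $C_F\ge2$ be a constant such that $|F(x)|\le C_Fn$ for all conditions and inputs.

**Lemma 4.** *Choose $p_0$ with $C_F2^{-p_0}\le\eta/4$. An expansion of $O(\log n)$ exponents with $\sum2^p\le C_Fn$ is completed in $O(\log n)$ rounds w.h.p.*

*Proof.* There are never more than $\eta n/4+O(\log n)$ bundles, so $\Omega(n)$ workers are empty. Give a bundle $p>p_0$ weight $4^p$, other bundles weight 0, and an unreleased exponent $p$ weight $2\cdot4^p$. In each step, each object of positive weight loses at least half of it with probability $\Omega(1/n)$. Apply Lemma 1(b). ∎

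## 5 Analysis of the Reading Routine

This section proves Theorem 1. We first describe an ideal process with independent samples. We then show that the samplers follow it, that the leader obtains accurate readings, and that the digits are correct.

### 5.1 The Ideal Signal

**Lemma 5.** *A function $\mathrm{Sq}$ as in Section 3.1 exists. The polynomial $P$ maps the annulus $0.3\le|z|\le0.7$ into itself.*

*Proof.* On $[0,1]$, the function $\frac{19}{4}v^2(1-v^2)^3$ increases up to $v=1/2$ and then decreases. Its maximum is below $0.51$, and its values at $0.3$ and $0.7$ exceed $0.3$. This proves the second statement.

Given samples $s_1,\dots,s_d$ and a tuple of eight indices, consider

$$\tfrac{19}{4}\,s_{i_1}s_{i_2}(1-s_{i_3}\bar s_{i_4})(1-s_{i_5}\bar s_{i_6})(1-s_{i_7}\bar s_{i_8}).$$

This expression has modulus at most 38. If the indices are distinct and the samples are independent with mean $z$, its expectation is $P(z)$.

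Its average over all tuples is $P(\frac1d\sum_i s_i)$, which has modulus below $0.51$. Only an $O(1/d)$ fraction of the tuples repeat an index. So for large $d$, the average over tuples of distinct indices always has modulus at most $0.6$.

Replace the uniform weights by nearby dyadic weights summing to 1. The resulting average $w$ is unbiased and dyadic, and satisfies $|w|\le0.7$. Hence $|\operatorname{Re}w|+|\operatorname{Im}w|\le1$. Let $\mathrm{Sq}$ return $\operatorname{sgn}\operatorname{Re}w$ with probability $|\operatorname{Re}w|$, return $\mathrm i\operatorname{sgn}\operatorname{Im}w$ with probability $|\operatorname{Im}w|$, and return 0 otherwise. A constant number of tosses suffices. ∎

Consider the preparation. By Lemma 4, w.h.p. the registers $u$ sum to $2^L<2n$. At least $n/3$ agents therefore have $u<3$. Lemma 1(b), applied to $\sum\max(0,u-3)$, shows that $u\le3$ everywhere at the end.

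Let $\mu_0$ be the law of a generation-0 sample drawn from the registers of a uniformly random agent. Its mean is

$$z_0=(1-\kappa)\frac{5\cdot2^L}{16n}+\mathrm i\,\frac{\kappa Y}{Mn}.$$

Since $\kappa=O(2^{-K})$, this point lies in the annulus. Let $\mu_{h+1}$ be the law of $\mathrm{Sq}$ on independent samples from $\mu_h$. The means satisfy $z_{h+1}=P(z_h)$. Writing $\theta=\arg z_0/(2\pi)$, we obtain

$$|z_h|\ge0.3,\qquad \frac{\arg z_h}{2\pi}\equiv2^h\theta\pmod 1.\tag{3}$$

The value of $n$ cancels in $\tan(2\pi\theta)$, which equals $Y2^{-L}$ times the left side of (1). That left side is within $O(2^{-3K})$ of the right side, and $0\le Y2^{-L}\le M$. Using $v-v^3/3\le\arctan v\le v$ for $v\ge0$, we get

$$0\le 2^{\ell-K-L}\frac Rm-\theta=O(2^{-3K}),\qquad 0\le\theta=O(2^{-K}).\tag{4}$$

### 5.2 The Samplers Follow the Signal

**Lemma 6.** *If $H$ is large enough, then w.h.p., at each step $t_h$, all but $2\varepsilon n$ samplers are at hour $h$ and hold a current sample.*

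*Proof.* The case $h=0$ follows from Lemma 3(b). Assume the statement for $h-1$. A sample of generation $h-1$ is dropped only in an $h$-early interaction. So throughout $I_h$, all but $3\varepsilon n$ samplers hold such a sample.

Give weight $d+d'+1$ to a sampler at an hour below $h$. Give a collecting sampler at hour $h$ a weight equal to the number of samples and tosses it still needs. Give weight 0 to all others.

Weights never increase. In each step of $I_h$, a positive weight decreases with probability $\Omega(1/n)$, because suitable clocks, samplers and coins each number $\Omega(n)$. The interval $I_h$ has $\Theta(Hn)$ steps. By Lemma 1(a), the total weight at $t_h$ is at most $\varepsilon n$. At most $\varepsilon n$ further samplers have passed hour $h$. ∎

**Lemma 7.** *If $N$ is large enough, then w.h.p. the following holds until $\tau=c_{Jb}$. For every $h$, the sum of $s-z_h$ over all current samples $s$ of generation $h$ has modulus $O(n^{0.8})$.*

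*Proof.* Split the sampling state of a sampler into its *class* $\chi$ and its *contents* $v$. The class records the hour and which of the places for samples and tosses are filled. The contents are the entries in those places. Let $\pi_\chi$ be the law under which the entries are independent, tosses are fair, and samples of generation $h$ have law $\mu_h$.

For a vector $X$ indexed by sampling states, put

$$(\Pi X)(\chi,v)=X(\chi,v)-\pi_\chi(v)\sum_{v'}X(\chi,v').$$

Then $\|\Pi\|\le2$. Call $X$ *ideal* if $\Pi X=0$. Let $X_t$ count the samplers in each state, and put $D_t=\Pi X_t$. It suffices to show that $\|D_t\|\le n^{0.8}$.

We start when all agents have entered the main phase. All clocks then still show hour 0. Each sampler copied the registers of a uniformly random other agent and then used independent tosses. Lemma 1(a) therefore gives $\|D_0\|=O(n^{0.7})$.

Let $Q_t$ be the stochastic matrix describing one meeting of a sampler with a uniformly random agent. Then

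$$\mathbb E_t\Delta X_t=\tfrac2n(Q_t-I)X_t+O(1/n),$$

where the error accounts for an agent not meeting itself. Define $\bar Q_t$ in the same way, except that a partner of class $\chi$ has its contents redrawn from $\pi_\chi$.

Changes of class do not depend on contents. So $\bar Q_t$ preserves the vectors whose sum over every class is zero. By the definition of the laws $\mu_h$, it also preserves ideal vectors. Hence $\Pi\bar Q_t=\bar Q_t\Pi$.

Only a collecting sampler reads its partner's contents. Let $a_tn$ be the number of collecting samplers. For fixed $X_t$, the vector $(Q_t-\bar Q_t)X_t$ is the image of $D_t$ under a linear map of norm at most $a_t$. Consequently,

$$\mathbb E_tD_{t+1}=\Big(I+\tfrac2n(\bar Q_t-I)\Big)D_t+\tfrac2n\Pi(Q_t-\bar Q_t)X_t+O(1/n)=T_tD_t+O(1/n).$$

The first matrix is stochastic, so $\|T_t\|\le1+4a_t/n$. Also $\|T_t-I\|=O(1/n)$.

By Lemma 3(b) with $h=0$, the steps before $\tau=c_0$ contribute $O(1)$ to $\sum_ta_t/n$. The remaining steps span at most $J(bH+12G)=O(K)$ ticks, since $G=O(b)$. The constant here does not depend on $N$. We may therefore choose $N$ so that $\prod_t(1+4a_t/n)\le n^{0.05}$. Lemma 1(c) now gives $\|D_t\|=O(n^{0.76}\log n)$. ∎

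### 5.3 The Leader Obtains Accurate Readings

**Lemma 8.** *If $C$ is large enough, the following holds with probability $1-o(1)$. The leader updates $q$ exactly once for each long hour $h$, and at that moment $|\hat z-z_h|=O(B^{-3})$. It then passes all ones of $q$ to scribes which remember hour $h$.*

*Proof.* Put $\delta=L^{-4}$. Fix a long hour $h$, and measure time by $\sigma=\tau-c_{h-1}\in[0,12G]$. We take $C$ so large that at most $\delta n$ clocks are more than $G/2$ from $\tau$. We also require that each constant-rate contraction below gains a factor $\delta$ within $G/2$ ticks.

*Synchronization.* Suppose that an interval of clock values contains $[\tau-G/2,\tau+G/2]$. The number $X$ of agents whose last clock lay outside the interval satisfies $\mathbb E_t\Delta X\le O(\delta)-\Omega(X/n)$. By Lemma 1(a), $X=O(\delta n)$ after $G/2$ ticks, and for as long as the assumption persists. Together with Lemma 3(b), this gives the following, each with $O(\delta n)$ exceptions.

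- For $\sigma\in[G,3G]$, the averagers are loading.
- For $\sigma\in[5G,11G]$, the averagers are not loading.
- For $\sigma\in[G,11G]$, the samplers are at hour $h$ and the free scribes remember hour $h$.

Let $f_tn$ be the number of current samples. For $\sigma\in[G,11G]$, Lemmas 6 and 7 show that $f_t\ge\eta/2$, and that these samples sum to $f_tnz_h+O(\delta n)$.

*The mean.* Consider the $\nu$ real averagers. The imaginary ones are treated in the same way. Let $S=\sum(a-\operatorname{Re}z_h)$. Rule (R4) preserves $S$. For $\sigma\in[G,3G]$, rule (R3) gives

$$\mathbb E_tS_{t+1}=(1-2f_t/n)S_t+O(\delta).$$

By Lemma 1(c), $|S|=O(\delta n)$ at $\sigma=3G$.

From this point on, split $S$ into the contributions of loading and non-loading averagers. Both are $O(\delta n)$ at $\sigma=3G$. A meeting with a clock moves an averager between the two sets with a probability that does not depend on its value. Rule (R3) contracts the first contribution in expectation, up to an error $O(\delta)$. Rule (R4) preserves the second.

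Thus Lemma 1(c) applies to this pair of sums, with a nonnegative matrix whose column sums are at most 1. It yields $|S|=O(\delta Gn)$ until $\sigma=11G$.

*The variance.* Let $X=\sum(a-\operatorname{Re}z_h)^2$. Averaging $a$ and $a'$ lowers $X$ by at least $(a-a')^2/2-1/(2L^2)$. The sum of $(a-a')^2/2$ over ordered pairs equals $\nu X-S^2$. Hence, for $\sigma\in[5G,11G]$,

$$\mathbb E_t\Delta X\le-\frac{\nu X-S^2}{n^2}+O(L^{-2}+\delta)\le-\frac{\eta X}{n}+O(L^{-2}).$$

By Lemma 1(a), $X=O(n/L^2)$ for $\sigma\in[6G,11G]$. In this interval, only $O(nB^6/L^2)=O(nL^{-1.7})$ averagers have an error above $B^{-3}$.

*The leader.* With probability $1-O(L\delta)$, every clock which the leader meets during the whole phase is within $G/2$ of $\tau$. For a fixed long hour, the following hold with probability $1-O(L^{-1.5})$.

- For $\sigma\in[6G,11G]$, the leader meets no averager with error above $B^{-3}$, and no free scribe remembering a wrong hour.
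- It meets a clock in each of the intervals $[G,3G]$ and $(9.5G,10G]$.
- It meets averagers of both roles in $[6G,8G]$.
- It meets at least $b+2$ free scribes in $[10G,11G]$.

The first item is a union bound over $O(Gn)$ steps. The others are Chernoff bounds. There are $O(L)$ long hours, so all these events hold together with probability $1-o(1)$.

On these events the leader is armed by $\sigma=3G$, and updates $q$ at some $\sigma\in[8.5G,10G]$. It cannot be armed again until $\sigma>11.5G$, when it no longer meets clocks in this writing segment. Both remembered values are accurate at the update. Since $q\le3B$ has at most $b+2$ binary places, writing ends by $\sigma=11G$. ∎

### 5.4 Proof of Theorem 1

Assume the event of Lemma 8. Let $q_2=0$, and let $q_{j+2}$ be the value computed in hour $jb$. Put $\Theta_i=\sum_{2\le j\le i}q_jB^{-j}$. We claim that

$$0\le\theta-\Theta_i\le3B^{-i}\qquad(2\le i\le J+2).\tag{5}$$

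The case $i=2$ follows from (4). Assume (5) for $i=j+1$, and put $\phi=B^j(\theta-\Theta_{j+1})\in[0,3/B]$. Modulo 1, we have $\phi\equiv B^j\theta-q_{j+1}/B$.

By (3) and Lemma 8, $\arg\hat z/(2\pi)$ is within $O(B^{-3})$ of $B^j\theta$ modulo 1. Since $B\to\infty$, the number $\hat\phi$ in (R5) satisfies $|\hat\phi-\phi|\le B^{-2}$. Therefore

$$B^2\phi-3\le\lfloor B^2\hat\phi\rfloor-1\le B^2\phi\le3B .$$

Truncation at 0 preserves these inequalities. So $0\le B^2\phi-q_{j+2}\le3$, which is (5) for $i=j+2$.

By (R6), a one at position $k$ of $q_{j+2}$ produces a digit of value $2^{K+L-\ell}B^{-(j+2)}2^k$, unless the exponent is negative. Without these omissions, $Z$ would grow by $2^{K+L-\ell}\Theta_{J+2}$. By (4), (5) and $B^J\ge2^{3K}$,

$$0\le\frac Rm-2^{K+L-\ell}\Theta_{J+2}=O(2^{L-\ell-2K}).$$

Each exponent occurs at most twice, because each $q_j$ has at most $b+2$ binary places. The omitted digits therefore have total value at most 2. The theorem follows. ∎

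## 6 Analysis of the Scaling Routine

This section proves Theorem 2. With one leader, all rules of SCALE preserve the identity

$$\sum r+\sum_{\text{tokens}}\text{value}-m\sum_{\substack{\text{bundles and}\\ \text{unreleased digits}}}2^p=R.\tag{6}$$

It remains to show that the phases complete their work.

**Phases (S1)–(S3).** Since $R\ge0$, we have $Z\le C_Fn$. By Lemma 4, all digits are deposited. This proves the case $\ell=0$.

Let $\ell>0$, and let $X$ be the total absolute value of the negative registers in (S2). There are at least $X/M$ registers of each sign. With $\beta=\rho/4$, we get

$$\mathbb E_t\Delta X\le-\frac{X^2}{M^2n^2}\le\frac{\beta^2-2\beta X/n}{M^2}.$$

By Lemma 1(a), $X\le\rho n/4$ at the end of (S2). Then $\sum|r|=2X+R\le\rho n$. Most workers thus remain empty in (S3), and by Lemma 1(b) all registers are converted into tokens.

**Phase (S4).** Relative to hour $h$, a token of level $h-g$ with $g\ge1$ is *late*. For $\xi\ge4$, its *$\xi$-weight* is $\xi^g$ if it is unflagged and $\frac34\xi^g$ if it is flagged. We use two potentials.

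- $W_h$ is the total 4-weight of the late tokens, plus the number of all other tokens.
- $V_h$ is the total $\xi$-weight of the late tokens, for $\xi=4^{100}$.

Flagging or splitting a late token removes at least a quarter of its contribution to either potential. Cancellation lowers $W_h$ and does not raise $V_h$. The potential $V_h$ never increases. The potential $W_h$ increases only when a token of level at least $h$ splits, and then by 1.

Each such split uses a flag set in an $h$-early interaction. By Lemma 3(b), there are at most $\varepsilon n$ such splits up to $t_h$. In particular, up to that step at most $2\varepsilon n$ tokens have level above $h$.

**Lemma 9.** *If $H$ is large enough, then w.h.p. $W_h(t_h)\le2\rho n$ for all $h\le\ell$.*

*Proof.* We prove by induction on $h$ both this bound and $\mathbb E V_h(t_h)\le n$. In the expectation, $V_h$ is set to 0 once an event used in the proof has failed. For $h=0$, we have $V_0=0$ and $W_0(t_0)\le\rho n+\varepsilon n$.

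Assume both bounds for $h-1$. At step $t_{h-1}$ we have $W_h\le4W_{h-1}\le8\rho n$. Hence $W_h\le9\rho n$ until $t_h$, and at least half of the workers are empty. By Lemma 3(a), in each step of $I_h$, each late token is flagged or split with probability $\Omega(1/n)$. The constants in this and the following rates do not depend on $H$.

At step $t_{h-1}$ we also have $V_h\le\xi(V_{h-1}+n)$. Therefore

$$\mathbb EV_h(t_h)\le e^{-\Omega(H)}\cdot2\xi n\le n .$$

By Markov's inequality, $V_h\le n^8$ throughout $[t_{h-1},t_h]$ with probability $1-O(n^{-7})$. Every 4-weight is then $O(n^{0.08})$, so Lemma 1(a) applies to the decreases of $W_h$.

Consider a step of $I_h$ with $W_h\ge\rho n$. There are two cases.

- The late tokens have 4-weight at least $\rho n/8$. They then produce an expected decrease of $\Omega(1)$.
- The late tokens have 4-weight below $\rho n/8$. Then at least $3\rho n/4$ tokens have level exactly $h$. By (6), their signs sum in absolute value to at most $2^hR+\rho n/8+2\varepsilon n\le\rho n/4$. Each sign thus occurs at least $\rho n/4$ times, and cancellation produces an expected decrease of $\Omega(1)$.

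If $W_h\ge\rho n$ held throughout $I_h$, the decreases would add up to $\Omega(Hn)$. For large $H$ this exceeds the available total of $9\rho n$. So $W_h$ falls below $\rho n$ during $I_h$. It gains at most $\varepsilon n$ between that step and $t_h$. ∎

After $t_\ell$, at least half of the clocks show the last hour $\ell$. Tokens of level $\ell$ are never flagged, so $W_\ell$ cannot increase and most workers stay empty. By Lemma 1(b), the late tokens disappear within $O(\log n)$ rounds. No leftover remains, and (6) gives $\sum y=2^\ell R$. This proves Theorem 2. ∎

## 7 Analysis of the Protocol for Semilinear Predicates

### 7.1 Proof of Proposition 1

The number of candidates is binomial, with mean in $[\eta/2,1]$. It equals 1 with probability $\Omega(1)$, and is at most $L$ w.h.p. A single candidate causes no objection. It suffices to show that, with between 2 and $L$ candidates, a duel produces an objection with probability $1-n^{-\Omega(1)}$. A constant number of duels then removes all candidates w.h.p.

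Let $\nu$ be the number of electors, and put $\omega=2\nu/n$ and $T=(\ln n)/\omega$. Measure time in rounds from the moment $\tau=c^*$. Each of the following statements fails with probability $n^{-\Omega(1)}$.

1. No candidate starts before time $-0.02T$. This follows from Lemma 2 and a union bound.
2. At most $n^{0.9}$ electors are colored by time $0.8T$. Indeed, candidates color at most $L^2$ electors. The expected number of copies of each grows at rate at most $(1+o(1))\omega$, for time at most $0.82T$. Markov's inequality applies.
3. All candidates finish by time $0.02T$. For small $\zeta$, this is a Chernoff bound.
4. Two fixed candidates toss different bits for some $p$.
5. For the first such $p$, both colors have $n^{0.7}$ copies by time $0.77T$. Indeed, a color with $j$ copies gains another with probability $(1-o(1))\omega j/n$ in each step. Its total waiting time is dominated by that of collecting $n^{0.7}$ coupons, each of probability $(1-o(1))\omega/n$. This exceeds $0.75T$ rounds with probability at most $n^{-0.05+o(1)}$.

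The two colors then meet within one further round, except with probability $e^{-\Omega(n^{0.4})}$. ∎

### 7.2 Correctness in Every Execution

The next lemma assumes nothing about the clocks, the sizes of the roles or the digits.

**Lemma 10.** *From every reachable configuration, a terminal configuration with the correct output is reached in $O(n^4)$ expected rounds.*

*Proof.* The first interaction creates a watchdog. By (A3), within $O(2^{4L})=O(n^4)$ expected rounds, some agent has an alarm or a claim. An alarm leads to a correct terminal configuration in $O(n^2)$ expected rounds, by Section 3.4.

If there is a claim and no alarm, then there is a signer. Within $O(\log n)$ expected rounds, all agents halt or an alarm is raised. If there are two signers, they raise an alarm within $O(n)$ expected rounds.

The remaining case is that all agents have halted, there is no alarm, and exactly one agent has ever signed. This configuration is terminal, and all agents have the same claim. We show that every condition $(F,m)$ of this claim holds.

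Let $U$ be the total of the registers $r$ and token values of the agents with the claim, plus the input coefficients of the agents without it. Immediately after signing, $U=F(x)$. Adopting the claim preserves $U$, and so do all rules on registers and tokens. A deposit lowers $U$ by $m2^p$ for some $p\ge0$. Thus at all times

$$F(x)-U\in\{0,m,2m,\dots\}.$$

In particular, $U$ is an integer. By (A2), in the final configuration all registers $r$ are zero and all tokens have level $L+1$. Hence $|U|\le n2^{-L-1}\le1/2$. So $U=0$, and the condition holds. ∎

### 7.3 Proof of Theorem 3

Each agent stores $O(1)$ bits and one field with $O(L)$ values, which gives the bound on states. Lemma 10 gives correctness and silence. It remains to bound the time. We first disregard rule (A3), and consider a cycle which starts without a claim.

**W.h.p., the cycle produces no claim or leads to termination.** By Proposition 1, there is at most one leader. Without a leader, nothing is signed. A unique leader has $O(\log n)$ interactions in the cycle, so it writes $O(\log n)$ digits.

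If a condition draws no objection, its test ended without a leftover. Then (6) gives $|R|\le n2^{-L-1}<1$, so $R=0$. Theorem 2 therefore applies to the verification of every signed condition, and that verification ends without a leftover. No new leftover can arise afterwards. The signer then halts, and a terminal configuration is reached within $O(\log n)$ rounds of the signing.

**With probability $\Omega(1)$, the cycle produces a claim.** There is exactly one leader with probability $\Omega(1)$. Consider a condition which holds. Initially $R=F(x)\ge0$, so Theorems 2 and 1 apply with $\ell=0$.

Suppose that they have been applied for some $\ell\le(N-2)K$. The new residual is nonnegative and satisfies

$$2^{\ell+K}R\le2m\,2^{(N-1)K}+O(2^{L-K})=O(2^{L-K})\le n/L .$$

So the theorems also apply for $\ell+K$. After the last stage,

$$0\le R\le2m+O(2^{L-(N+1)K})<3m .$$

All of this holds with probability $1-o(1)$, because $N$ is constant. Since $m$ divides $R$, we have $R\in\{0,m,2m\}$. The leader's two tosses make $R=0$ with probability at least $1/4$. In that case the test leaves no leftover w.h.p., by Theorem 2. The number of groups is constant, so with probability $\Omega(1)$ this happens in all of them, and the leader signs.

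**Conclusion.** A cycle takes $O(\log n)$ rounds. Consider the first $C''\log n$ cycles, for a large constant $C''$. Outside an event of probability $O(n^{-6}\log n)$, one of them produces a claim and termination follows. The number of cycles used has a geometric tail, and contributes $O(\log n)$ to the expected time. By Lemma 10, the exceptional event contributes $O(n^{-2}\log n)$.

Finally, rule (A3) fires during these $O(n\log^2n)$ steps with probability $O(n^{-3}\log^2n)$. The slow protocol then needs $O(n^2)$ expected rounds, which contributes $o(1)$.

The expected running time is therefore $O(\log n)$. With probability $1-O(n^{-2})$, the running time is $O(\log^2n)$. ∎

## References

[1] D. Alistarh, J. Aspnes, D. Eisenstat, R. Gelashvili, R. L. Rivest. Time-space trade-offs in population protocols. *SODA*, 2017.

[2] D. Alistarh, J. Aspnes, R. Gelashvili. Space-optimal majority in population protocols. *SODA*, 2018.

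[3] D. Angluin, J. Aspnes, Z. Diamadi, M. J. Fischer, R. Peralta. Computation in networks of passively mobile finite-state sensors. *Distributed Computing* 18(4), 2006.

[4] D. Angluin, J. Aspnes, D. Eisenstat. Fast computation by population protocols with a leader. *Distributed Computing* 21(3), 2008.

[5] D. Angluin, J. Aspnes, D. Eisenstat, E. Ruppert. The computational power of population protocols. *Distributed Computing* 20(4), 2007.

[6] A. Belleville, D. Doty, D. Soloveichik. Hardness of computing and approximating predicates and functions with leaderless population protocols. *ICALP*, 2017.

[7] P. Berenbrink, G. Giakkoupis, P. Kling. Optimal time and space leader election in population protocols. *STOC*, 2020.

[8] P. Czerner, R. Guttenberg, M. Helfrich, J. Esparza. Fast and succinct population protocols for Presburger arithmetic. *Journal of Computer and System Sciences*, 2024.

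[9] D. Doty, M. Eftekhari, L. Gąsieniec, E. Severson, G. Stachowiak, P. Uznański. A time and space optimal stable population protocol solving exact majority. *FOCS*, 2021. arXiv:2106.10201.

[10] B. Dudek, A. Kosowski. Universal protocols for information dissemination using emergent signals. *STOC*, 2018. arXiv:1705.09798.

[11] L. Gąsieniec, T. Grodzicki, T. Jurdziński, J. Kowalski, G. Stachowiak. Efficient stable population protocols for parity and beyond. *DISC*, 2026. arXiv:2512.20163.

[12] L. Gąsieniec, T. Grodzicki, G. Stachowiak. Efficient stable word-RAM simulation by population protocols. arXiv:2611.06178, 2026.

[13] M. S. Keane, G. L. O'Brien. A Bernoulli factory. *ACM Transactions on Modeling and Computer Simulation* 4(2), 1994.

[14] A. Yu. Kitaev. Quantum measurements and the Abelian stabilizer problem. arXiv:quant-ph/9511026, 1995.

[15] A. Kosowski, P. Uznański. Population protocols are fast. arXiv:1802.06872, 2018.

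[16] D. Los, T. Sauerwald. Balanced allocations with incomplete information: the power of two queries. *ITCS*, 2022.

[17] Y. Peres, K. Talwar, U. Wieder. Graphical balanced allocations and the $(1+\beta)$-choice process. *Random Structures & Algorithms* 47(4), 2015.
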